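\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Poly}{Poly}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator*{\tfib}{tfib}
\newcommand{\one}{\mathbf{1}}
\newcommand{\A}{\mathcal{A}}
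\newcommand{\OO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sad}{S^{\mathrm{ad}}}

\begin{document}

\title{On Discriminants, Towers, and the Motivic Miller Splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove the analogue of Miller's splitting of Stiefel manifolds in the stable motivic homotopy
category. The splitting holds over $\Spec\Z$, with no primes inverted, and extends to modules over
an Azumaya algebra. In particular, for a central simple algebra $A$ of any degree, it decomposes
$GL_1(A)$ into twisted suspension spectra of the generalized Severi--Brauer varieties of $A$.
The proof attaches a finite tower to the complement of a discriminant and splits the tower by
sections. The same criterion gives motivic versions of the theorems of Cohen--Cohen--Mann--Milgram
and Vassiliev on spaces of polynomials.

\vspace{10pt}
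\noindent
MSC: 14F42, 55P42, 14M15, 16K20
\end{abstract}

\section{Introduction}

A theorem of H.~Miller~\cite{Miller} decomposes the stable homotopy type of the unitary group:
$$\Sigma^\infty U(n)_+\simeq\bigvee_{k=0}^n\Sigma^\infty \Gr_k(\mathbb C^n)^{\mathrm{ad}_k}.$$
The summands are Thom spaces of the adjoint bundles over the Grassmannians, and there is a similar
formula for every Stiefel manifold.

Stiefel manifolds and Grassmannians have algebraic models over $\Z$, so one can ask whether the
splitting exists in the stable motivic homotopy category $\SH$. The classical
proofs~\cite{Miller,Crabb} use Hermitian metrics and the Cayley transform, and do not carry over.
Even the summands need a new definition. The top cell of $GL_k$ is the sphere $S^{k^2,k(k+1)/2}$,
which is not the Thom spectrum of a vector bundle.

The earlier results known to us concern Voevodsky motives and cohomology theories.
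Williams~\cite{Williams} computed the motivic cohomology of Stiefel varieties, and
Biglari~\cite{Biglari} studied the motives of split reductive groups. We also recall a decomposition
of motives in the style of Miller, due to W.~S.~Gant. For a central simple algebra $A$,
Suslin~\cite{Suslin} studied the $K$-theory and $K$-cohomology of $GL_1(A)$.
Shinder~\cite{Shinder} and Merkurjev~\cite{Merk} treated the motives of $GL_1(A)$ and $SL_1(A)$ when
the degree of $A$ is prime. A decomposition of motives does not determine a stable homotopy type,
since it loses attaching maps such as the Hopf map $\eta$. To our knowledge the splitting in $\SH$
was open even for $GL_n$ over a field, and no such decomposition of the motive of $GL_1(A)$ was
known in arbitrary degree. The literature is quoted from memory, and we could not check this
account against all recent work.

In seeking a splitting criterion we follow McCarthy and Minasian~\cite{MM}. They split a Goodwillie tower using sections
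to the first approximation only, taken at a family of base points. From these sections they lift
each layer to the top of the tower, and then conclude by induction. We prove a similar criterion for
a tower of geometric origin.

Let $E$ be a smooth $X$-scheme whose points have a \emph{depth}, such as the corank of a matrix.
Let $E_{\le k}$ be the open set of points of depth at most $k$. We are interested in the suspension
spectrum $[E_{\le0}]=\Sigma^\infty (E_{\le 0})_+$. Suppose the locus of depth at least $k$ is the
image of a proper map $Z_k\to E$, where $Z_k$ is a vector bundle over a smooth $X$-scheme $B_k$.
Write $Z_k^\circ\subset Z_k$ for the part of depth exactly $k$. Sections~\ref{sec:towers}
and~\ref{sec:split} make this precise under the name of a \emph{linear resolution}, and attach to it
a finite tower with top term $[E_{\le0}]$.

\begin{theorem}\label{thm:A}
The tower of a linear resolution splits if, for every $k$, the map $[Z_k^\circ]\to\one$ has a
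section in $\SH(B_k)$.
\end{theorem}

In our examples $Z_k^\circ$ is a smaller instance of the original problem, over the base $B_k$, and
$[Z_k^\circ]\to\one$ is the map to the bottom of its own tower. As in~\cite{MM}, sections are
therefore needed only at the bottom.

Our main application solves the problem above. Let $\A$ be an Azumaya algebra on $X$; the case
$\A=\OO_X$ is that of vector bundles. To an $\A$-module $U$ we attach a spectrum $\Sad(U)$, built
from the Tits building of $U$.

\begin{theorem}\label{thm:B}
Let $V$ and $N$ be locally projective $\A$-modules of finite type, with $V$ of reduced rank $n$.
Let $b_k:\Gr_k(V)\to X$ be the Grassmannian of submodules of reduced rank $k$, and let $U$ be its
tautological submodule. Then in $\SH(X)$
$$[\Inj(V,V\oplus N)]\simeq\bigoplus_{k=0}^n b_{k\sharp}\bigl(\Sad(U)\otimes\Th(\Hom(U,N))\bigr).$$
Each $\Sad(U)$ is $\otimes$-invertible. If $\A=\OO_X$, it is Zariski locally $S^{k^2,k(k+1)/2}$.
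\end{theorem}

This covers $GL_n$, $SL_n$, all Stiefel varieties $GL_{n+r}/GL_r$, and $GL_1(A)$. We do not treat
the symplectic groups, the orthogonal groups, or $SL_1(A)$ for nonsplit $A$.

The second application concerns the scheme $\Poly^{r,\nu}_d$ of $r$-tuples of monic polynomials of
degree $d$ with no common root of multiplicity at least $\nu$. Thus $\Poly^{1,2}_d$ is the unordered
configuration space $\Conf_d(\mathbb A^1)$, and $\Poly^{r,1}_d$ is the scheme
$\Rat_d(\mathbb P^{r-1})$ of based maps $\mathbb P^1\to\mathbb P^{r-1}$ of degree $d$.

\begin{theorem}\label{thm:C}
There are objects $L_k\in\SH(\Z)$ with the following property. Let $s=r\nu-1\geq1$. Then
$$[\Poly^{r,\nu}_d]\simeq\bigoplus_{k=0}^{\lfloor d/\nu\rfloor}S^{2sk,sk}\otimes L_k$$
over $\Z$ if $\nu=1$, and over $\Z[1/d!]$ in general. In particular,
$[\Conf_d(\mathbb A^1)]\simeq[\Rat_{\lfloor d/2\rfloor}(\mathbb P^1)]$ over $\Z[1/d!]$.
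\end{theorem}

The corresponding topological results go back to Cohen, Cohen, Mann and Milgram~\cite{CCMM} and to
Vassiliev~\cite{Vas}. Farb and Wolfson~\cite{FW} compared the point counts and \'etale cohomology of
these schemes, and Horel~\cite{Horel} studied the motive of $\Conf_d(\mathbb A^1)$.

Two further ideas are borrowed. Resolving a discriminant by flags is due to Vassiliev~\cite{Vas};
see Das and Howe~\cite{DH} for an algebraic form. Splitting a spectrum by playing an increasing
filtration against a tower is Arone's method in orthogonal calculus~\cite{Arone}.

In Section~\ref{sec:towers} we fix notation and construct the tower. Theorem~\ref{thm:A} is proved
in Section~\ref{sec:split}. Section~\ref{sec:stiefel} proves Theorem~\ref{thm:B} and discusses
special cases, and Section~\ref{sec:poly} proves Theorem~\ref{thm:C}. One technical result on Tits
buildings is stated in Section~\ref{sec:stiefel} and proved in Section~\ref{sec:tits}.

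\section{Towers and Layers}\label{sec:towers}

All schemes are separated, noetherian and of finite Krull dimension. We regard $\SH(X)$ as a stable
symmetric monoidal $\infty$-category with unit $\one$; pullback functors are symmetric monoidal.
We use only the following standard facts. For (F1)--(F5) see~\cite{Ayoub,CD,Hoyois}, and for (F6)
see~\cite[Proposition B.3]{BH}.

\begin{itemize}
\item[(F1)] For $g:Y\to X$ smooth, $g^*$ has a left adjoint $g_\sharp$, which satisfies base change
and the projection formula. We write $[Y]=g_\sharp\one$. If $Y$ is a torsor under a vector bundle,
then $[Y]\to\one$ is an equivalence.
\item[(F2)] The Thom spectrum $\Th(W)$ of a vector bundle is invertible, commutes with base change,
and is multiplicative in short exact sequences. Also $\Th(\OO)=S^{2,1}$.
\item[(F3)] For $g$ of finite type there is a functor $g_!$, compatible with composition and
satisfying base change and the projection formula. We have $g_!\simeq g_*$ for $g$ proper, and
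$g_\sharp\simeq g_!(\Th(T_g)\otimes-)$ for $g$ smooth.
\item[(F4)] For a closed immersion $i$ with open complement $u$, there is a cofiber sequence
$u_\sharp u^*\to\mathrm{id}\to i_*i^*$. Pullback to the reduced subscheme is an equivalence of
categories.
\item[(F5)] For $g$ smooth and proper, $g_*\one$ is dualizable.
\item[(F6)] The pullbacks $\SH(X)\to\SH(\kappa(x))$, for $x\in X$, are jointly conservative.
\end{itemize}

For a proper map $f:Z\to E$, put $\Gamma_E(Z)=f_*\one\in\SH(E)$. This is a contravariant functor of
$Z$, and by (F3) it commutes with base change. Call a morphism a \emph{pointwise bijection} if it is
bijective on $K$-points for every field $K$.

\begin{lemma}\label{lem:point}
If $g:Z'\to Z$ is a proper pointwise bijection, then $\one\to g_*\one$ is an equivalence.
\end{lemma}

\begin{proof}
The fiber over $x\in Z$ has a $\kappa(x)$-rational point and no other point. Its reduced subscheme
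is therefore $\Spec\kappa(x)$. Apply base change, (F4) and (F6).
\end{proof}

Write $\langle n\rangle=\{1,\dots,n\}$. The \emph{total fiber} of a cube $J\mapsto F(J)$, indexed by
the subsets of a finite set, is the fiber of $F(\emptyset)\to\lim_{J\ne\emptyset}F(J)$. For any index
$i$ there is a fiber sequence
\begin{equation}\label{eq:tfib}
\tfib_J F(J)\longrightarrow\tfib_{J\not\ni i}F(J)\longrightarrow\tfib_{J\not\ni i}F(J\cup\{i\}).
\end{equation}
So the total fiber vanishes if all edges in one direction are equivalences.

\begin{definition}\label{def:res}
Consider a cube of proper $E$-schemes $Z_J$, for $J\subset\langle n\rangle$, with $Z_\emptyset=E$
and with maps $Z_{J'}\to Z_J$ for $J\subset J'$. Put $Z_k=Z_{\{k\}}$ and $Z_0=E$, with structure maps
$f_k:Z_k\to E$. The \emph{depth} of $x\in E$ is the largest $k$ for which the fiber $Z_{k,x}$ is
nonempty. The cube is a \emph{resolution} if, for every point $x$ of depth $\delta\ge1$ and every
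$J\not\ni\delta$, the map $Z_{J\cup\{\delta\},x}\to Z_{J,x}$ is a pointwise bijection.
\end{definition}

Since the $f_k$ are proper, the points of depth at most $k$ form an open subscheme
$u_k:E_{\le k}\to E$. We put $Z_k^\circ=f_k^{-1}(E_{\le k})$.

\begin{definition}
The \emph{tower} of a resolution is $P_n\to\cdots\to P_1\to P_0=\one$, where
$$P_k=\tfib_{J\subset\langle k\rangle}\Gamma_E(Z_J).$$
Its $k$th \emph{layer} $D_k$ is the fiber of $P_k\to P_{k-1}$, with the convention $P_{-1}=0$.
\end{definition}

By \eqref{eq:tfib} we have $D_k\simeq f_{k*}\mu_k$, where $\mu_0=\one$ and
\begin{equation}\label{eq:mu}
\mu_k=\Sigma^{-1}\tfib_{J\subset\langle k-1\rangle}\Gamma_{Z_k}(Z_{J\cup\{k\}})\in\SH(Z_k)
\qquad(k\ge1).
\end{equation}

\begin{proposition}\label{prop:tower}
For a resolution the following hold.

{\bf 1.} The map $u_k^*P_n\to u_k^*P_k$ is an equivalence for every $k$.

{\bf 2.} $P_n\simeq u_{0\sharp}\one$.
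\end{proposition}

\begin{proof}
For $j>k$ the scheme $Z_j$ is empty over $E_{\le k}$, so $u_k^*D_j=0$. This proves the first
statement. In particular $u_0^*P_n\simeq\one$.

Let $x$ have depth $\delta\ge1$. By base change and Lemma~\ref{lem:point}, all edges in direction
$\delta$ of the cube $x^*\Gamma_E(Z_J)$ are equivalences. Hence $x^*P_n=0$. By (F6), $P_n$ vanishes
on the complement of $E_{\le0}$, and (F4) gives
$P_n\simeq u_{0\sharp}u_0^*P_n\simeq u_{0\sharp}\one$.
\end{proof}

\section{Splitting of Towers}\label{sec:split}

From now on $e:E\to X$ is smooth. Applying $e_\sharp$, we obtain a tower in $\SH(X)$ whose top term
is $[E_{\le0}]$. We first single out the resolutions whose layers can be computed.

\begin{definition}\label{def:linear}
A resolution is \emph{linear} if for each $0\le k\le n$ we are given a smooth map $b_k:B_k\to X$,
a vector bundle structure $z_k:Z_k\to B_k$ over $X$, and objects $m_k,\omega_k\in\SH(B_k)$ such that
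$$\mu_k\simeq z_k^*m_k,\qquad
\Th(f_k^*T_{E/X})\otimes\Th(T_{Z_k/X})^{-1}\simeq z_k^*\omega_k.$$
\end{definition}

The next statement is the precise form of Theorem~\ref{thm:A}.

\begin{theorem}\label{thm:split}
For a linear resolution the following hold.

{\bf 1.} $e_\sharp D_k\simeq b_{k\sharp}(m_k\otimes\omega_k)$.

{\bf 2.} If $[Z_k^\circ]\to\one$ has a section in $\SH(B_k)$ for every $0\le k\le n$, then the tower
$e_\sharp P_\bullet$ splits. In particular
$$[E_{\le0}]\simeq\bigoplus_{k=0}^n b_{k\sharp}(m_k\otimes\omega_k).$$
\end{theorem}

\begin{proof}
Fix $k$, and drop it from the notation $f,z,b,u,m,\omega$. The map $f$ is proper, while $e$ and
$ef=bz$ are smooth. So (F3) and (F1) give equivalences, natural in $F\in\SH(Z_k)$,
\begin{equation}\label{eq:push}
e_\sharp f_*F\simeq(ef)_!\bigl(\Th(f^*T_{E/X})\otimes F\bigr)
\simeq(bz)_\sharp(z^*\omega\otimes F)\simeq b_\sharp(\omega\otimes z_\sharp F).
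\end{equation}
Take $F=z^*m$. Since $z_\sharp z^*m\simeq[Z_k]\otimes m\simeq m$, we get the first statement.

We turn to the second. Let $v:Z_k^\circ\to Z_k$ be the inclusion, and let
$$\theta:u_\sharp\one\otimes D_k\longrightarrow D_k$$
be induced by the counit $u_\sharp\one\to\one$. By base change, $f^*u_\sharp\one\simeq v_\sharp\one$.
By the projection formula, $\theta$ is therefore $f_*$ applied to
$v_\sharp\one\otimes z^*m\to z^*m$. The naturality of \eqref{eq:push} identifies $e_\sharp\theta$
with
$$b_\sharp\bigl(\omega\otimes m\otimes[Z_k^\circ]\bigr)\longrightarrow b_\sharp(\omega\otimes m).$$
By hypothesis this map has a section $\sigma_k$.

We use $\sigma_k$ to lift the $k$th layer to the top of the tower. By
Proposition~\ref{prop:tower}, the map $u_\sharp\one\otimes P_n\to u_\sharp\one\otimes P_k$ is an
equivalence. Define $s_k$ to be the composite
$$e_\sharp D_k\xrightarrow{\ \sigma_k\ }e_\sharp(u_\sharp\one\otimes D_k)\longrightarrow
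e_\sharp(u_\sharp\one\otimes P_k)\xleftarrow{\ \simeq\ }e_\sharp(u_\sharp\one\otimes P_n)
\longrightarrow e_\sharp P_n.$$
Let $p_k:e_\sharp P_n\to e_\sharp P_k$ be the projection and let
$d_k:e_\sharp D_k\to e_\sharp P_k$ be the inclusion of the layer. The counit is natural, so
$$p_k\circ s_k\simeq d_k\circ e_\sharp\theta\circ\sigma_k\simeq d_k.$$

It remains to show, by induction on $k$, that
$$\phi_k=p_k\circ(s_0,\dots,s_k):\bigoplus_{j\le k}e_\sharp D_j\longrightarrow e_\sharp P_k$$
is an equivalence. For $k=0$ this map is the equivalence $d_0$. For $k>0$, put
$a=p_k\circ(s_0,\dots,s_{k-1})$. The composite of $a$ with $e_\sharp P_k\to e_\sharp P_{k-1}$ is the
equivalence $\phi_{k-1}$. Thus $a\phi_{k-1}^{-1}$ splits the fiber sequence
$$e_\sharp D_k\xrightarrow{\ d_k\ }e_\sharp P_k\longrightarrow e_\sharp P_{k-1},$$
and $\phi_k=(a,d_k)$ is an equivalence. The case $k=n$, together with
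Proposition~\ref{prop:tower}, gives the decomposition.
\end{proof}

\begin{example}
The hypothesis cannot be dropped. Let $E$ be a vector bundle over $X$, let $n=1$, and let $Z_1$ be
the zero section. The tower is the fiber sequence
$$\Sigma^{-1}\Th(E)\longrightarrow[E\setminus0]\longrightarrow\one.$$
The condition for $k=1$ is automatic. The condition for $k=0$ says exactly that this sequence
splits, that is, that the stable Euler class $\one\to\Th(E)$ vanishes.
\end{example}

\section{Stiefel Varieties and Splitting}\label{sec:stiefel}

\subsection{On Splitting the Stiefel Variety}

Let $\A$ be an Azumaya algebra of constant degree on $X$. By a \emph{module} we mean a right
$\A$-module which is locally free of constant finite rank over $\OO_X$. Such a module is locally
projective over $\A$. Its \emph{rank} is its reduced rank, namely the $\OO_X$-rank divided by the
degree of $\A$. Submodules are required to be locally direct summands, which is automatic over a
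field.

\'Etale locally, Morita equivalence identifies modules with vector bundles of the same rank. Hence
$\Hom(V,W)=\Hom_\A(V,W)$ is a vector bundle of rank $\rk V\cdot\rk W$, and $\Hom$ is exact in each
variable. We let $\Inj(V,W)$ be the open subscheme of fiberwise injective maps. The scheme
$\Fl_J(V)$ of flags of submodules $(U_j)_{j\in J}$ with $\rk U_j=j$ is smooth and proper over $X$.
The tangent bundle of $\Gr_k(V)=\Fl_{\{k\}}(V)$ is $\Hom(U,V/U)$.

\begin{definition}
For a module $V$ of rank $n\ge1$ put
$$m(V)=\Sigma^{-1}\tfib_{J\subset\langle n-1\rangle}\Gamma_X(\Fl_J(V)),\qquad
\Sad(V)=m(V)\otimes\Th(\End V).$$
We also put $m(0)=\Sad(0)=\one$.
\end{definition}

Both objects commute with base change. In rank one, $m(V)=\Sigma^{-1}\one$ and $\End V=\OO_X$, so
$\Sad(V)=S^{1,1}$. We postpone the proof of the following result to Section~\ref{sec:tits}.

\begin{proposition}\label{prop:tits}
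For every module $V$, the object $m(V)$ is invertible. If $\A=\OO_X$ and $V=\OO_X^n$, then
$m(V)\simeq S^{-n^2,-n(n-1)/2}$, and so $\Sad(V)\simeq S^{n^2,n(n+1)/2}$.
\end{proposition}

\begin{remark}
This remark explains the notation and is not used later. For a Hermitian vector space $V$, the
spectral theorem identifies the homotopy colimit of the flag manifolds $\Fl_J(V)$, $J\neq\emptyset$,
with the unit sphere in the traceless Hermitian operators. So the topological counterpart of $m(V)$
is the dual of the sphere on all Hermitian operators. Since $\End V$ is the sum of the Hermitian and
the skew-Hermitian operators, the counterpart of $\Sad(V)$ is Miller's adjoint sphere.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $E=\Hom(V,V\oplus N)$. For $J\subset\langle n\rangle$, let $Z_J\subset E\times_X\Fl_J(V)$ be the
closed subscheme of pairs $(\alpha,(U_j))$ such that $\alpha$ vanishes on every $U_j$. These schemes
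are proper over $E$ and form a cube.

Let $x\in E$ correspond to a map $\alpha$ over $\kappa(x)$, and let $\delta=\rk\ker\alpha$. For a
field $K\supset\kappa(x)$, the $K$-points of $Z_{J,x}$ are the flags contained in
$\ker\alpha\otimes K$. Hence $x$ has depth $\delta$. Every such flag extends uniquely by a member of
rank $\delta$, namely by the kernel itself. So the cube is a resolution, and
$E_{\le0}=\Inj(V,V\oplus N)$.

Next we check that it is linear. Take $B_k=\Gr_k(V)$. Then $Z_k$ is the total space of
$\Hom(V/U,V\oplus N)$. For $J\subset\langle k-1\rangle$ we have $Z_{J\cup\{k\}}=\Fl_J(z_k^*U)$, so
\eqref{eq:mu} gives $\mu_k\simeq z_k^*m(U)$. The tangent bundle of $Z_k$ over $X$ is an extension of
the pullback of $\Hom(U,V/U)$ by the pullback of $\Hom(V/U,V\oplus N)$. By (F2) we may take
\begin{align*}
\omega_k&=\Th(\Hom(V,V\oplus N))\otimes\Th(\Hom(V/U,V\oplus N))^{-1}\otimes\Th(\Hom(U,V/U))^{-1}\\
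&\simeq\Th(\Hom(U,V\oplus N))\otimes\Th(\Hom(U,V/U))^{-1}\\
&\simeq\Th(\End U)\otimes\Th(\Hom(U,N)).
\end{align*}
Thus $m(U)\otimes\omega_k\simeq\Sad(U)\otimes\Th(\Hom(U,N))$.

Finally we construct the sections. Over $B_k$ we have $Z_k^\circ=\Inj(V/U,V\oplus N)$. Let
$R\to B_k$ be the scheme of sections of $V\to V/U$, which is a torsor under $\Hom(V/U,U)$. A section
of $V\to V/U$ is injective, so there is a map $R\to Z_k^\circ$ over $B_k$. The composite
$$[R]\longrightarrow[Z_k^\circ]\longrightarrow\one$$
is an equivalence by (F1). Therefore $[Z_k^\circ]\to\one$ has a section, and
Theorem~\ref{thm:split} gives the decomposition. The assertions about $\Sad(U)$ follow from
Proposition~\ref{prop:tits}.
\end{proof}

\subsection{Some Special Cases}

For an object $\xi\in\SH(\Gr_k(V))$ we write $\Gr_k(V)^\xi$ for $b_{k\sharp}\xi$.

\begin{corollary}
In $\SH(\Z)$, and hence over every base, there are equivalences
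$$[GL_n]\simeq\bigoplus_{k=0}^n\Gr_k(\OO^n)^{\Sad(U)},\qquad
[SL_n]\simeq\bigoplus_{k=0}^{n-1}\Gr_k(\OO^{n-1})^{\Sad(U)\otimes\Th(U^\vee)}.$$
In particular, $S^{1,1}\otimes[\mathbb P^{n-1}]$ and the top cell $S^{n^2,n(n+1)/2}$ are direct
summands of $[GL_n]$.
\end{corollary}

\begin{proof}
For $GL_n$ take $V=\OO^n$ and $N=0$. The two summands named at the end are those with $k=1$ and
$k=n$. For $SL_n$, forgetting the last column makes $SL_n$ a vector bundle torsor over
$\Inj(\OO^{n-1},\OO^n)$. Now take $V=\OO^{n-1}$ and $N=\OO$.
\end{proof}

In the same way, $GL_{n+r}/GL_r$ is a vector bundle torsor over $\Inj(\OO^n,\OO^{n+r})$. So
Theorem~\ref{thm:B} splits all of these homogeneous spaces.

Now let $A$ be a central simple algebra of degree $n$ over a field. The Grassmannian $\Gr_k(A)$ is
the generalized Severi--Brauer variety $SB_k(A)$ of right ideals of reduced dimension $k$. Taking
$V=A$ and $N=0$ gives the following.

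\begin{corollary}
There is an equivalence
$$[GL_1(A)]\simeq\bigoplus_{k=0}^n SB_k(A)^{\Sad(U)}.$$
The summand with $k=1$ is $S^{1,1}\otimes[SB_1(A)]$, and the summand with $k=n$ is the invertible
spectrum $\Sad(A)$.
\end{corollary}

Passing to motives, we obtain an integral decomposition of the motive of $GL_1(A)$ for every $A$.

\section{Polynomials and Splitting}\label{sec:poly}

Let $M_k\cong\mathbb A^k$ be the scheme of monic polynomials of degree $k$ in one variable $t$. For
$J\subset\langle k-1\rangle$, let $\mathrm{Div}_J\to M_k$ classify chains $(g_j)_{j\in J}$ of monic
divisors of the universal polynomial, with $\deg g_j=j$ and $g_j\mid g_{j'}$ for $j<j'$.
Multiplication of monic polynomials is a finite morphism, so $\mathrm{Div}_J$ is finite over $M_k$.
Put $m_0=\one$, and for $k\ge1$ put
$$m_k=\Sigma^{-1}\tfib_{J\subset\langle k-1\rangle}\Gamma_{M_k}(\mathrm{Div}_J).$$
Define $L_k=b_{k\sharp}m_k$, where $b_k:M_k\to\Spec\Z$ is the structure map. These objects commute
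with base change and do not depend on $r$, $\nu$ or $d$.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $X=\Spec\Z$ if $\nu=1$, and $X=\Spec\Z[1/d!]$ otherwise. Put $E=(M_d)^r$ and
$n=\lfloor d/\nu\rfloor$. For $J\subset\langle n\rangle$, let $Z_J$ classify tuples
$h=(h_1,\dots,h_r)\in E$ together with a chain $(g_j)_{j\in J}$ of monic polynomials, as above, such
that $g_j^\nu\mid h_i$ for all $i$ and $j$. These schemes are finite over $E$.

Let $h$ be a tuple over a residue field $K$ of $E$. Over an algebraic closure of $K$, set
$$G(h)=\prod_a(t-a)^{e_a},\qquad e_a=\min_i\lfloor\mathrm{ord}_a(h_i)/\nu\rfloor.$$
This polynomial has coefficients in $K$. For $\nu=1$ it is the greatest common divisor of the $h_i$.
For $\nu>1$ the characteristic of $K$ is zero or exceeds $d$, so the roots $a$ are separable over
$K$, and $G(h)$ is Galois invariant.

Over any field containing $K$, a monic polynomial $g$ satisfies $g^\nu\mid h_i$ for all $i$ if and
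only if $g\mid G(h)$. So the depth of $h$ is $\delta=\deg G(h)$. Every chain extends uniquely by a
member of degree $\delta$, namely by $G(h)$. Hence the cube is a resolution, and
$E_{\le0}=\Poly^{r,\nu}_d$.

Division by $g_k^\nu$ gives an isomorphism
$$Z_k\cong M_k\times(M_{d-\nu k})^r.$$
We take $B_k=M_k$, with $z_k$ the first projection. Then $\mu_k\simeq z_k^*m_k$ by \eqref{eq:mu}.
The tangent bundles of $E$ and $Z_k$ are trivial, and their ranks differ by
$$rd-k-r(d-\nu k)=sk.$$
So the resolution is linear, with $\omega_k=S^{2sk,sk}$.

Since $G(g^\nu h)=g\,G(h)$, we have $Z_k^\circ\cong M_k\times\Poly^{r,\nu}_{d-\nu k}$. A section of
$Z_k^\circ\to M_k$ therefore exists as soon as $\Poly^{r,\nu}_c$ has an $X$-point, where
$c=d-\nu k$. If $c=0$, take the unique tuple. If $c>0$ and $r\ge2$, take $(t^c,t^c+1,\dots,t^c+1)$.
If $c>0$ and $r=1$, then $\nu\ge2$, and we take $(t-1)(t-2)\cdots(t-c)$. Its roots are distinct in
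every residue field of $X$.

Theorem~\ref{thm:split} now gives the decomposition. It depends only on $s$ and
$\lfloor d/\nu\rfloor$, and therefore
$$[\Poly^{r,\nu}_d]\simeq[\Rat_{\lfloor d/\nu\rfloor}(\mathbb P^{r\nu-1})]$$
over $X$. The last assertion of the theorem is the case $r=1$, $\nu=2$.
\end{proof}

\section{The Motivic Tits Building}\label{sec:tits}

We still owe the proof of Proposition~\ref{prop:tits}: the object $m(V)$ is invertible, and it is a
sphere when $V$ is a trivial vector bundle. The main step is a motivic form of the Solomon--Tits
theorem, modelled on the complementation formula of Bj\"orner and Walker~\cite{BW}.

\begin{lemma}\label{lem:levi}
Let $V=V_1\oplus V_2$, where $V_1$ and $V_2$ have ranks $n_1,n_2\ge1$. Then
$$m(V)\simeq\Th(\Hom(V_2,V_1))^{-1}\otimes m(V_1)\otimes m(V_2).$$
\end{lemma}

\begin{proof}
Let $n=n_1+n_2$. We filter the cube $\Gamma_X(\Fl_J(V))$ according to the position of a flag
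relative to $V_1$.

\medskip\noindent\emph{Paths.}
A \emph{path} is a function $w:\{0,\dots,n\}\to\Z$ with $w(0)=0$ and $w(n)=n_1$ whose steps
$w(i)-w(i-1)$ are $0$ or $1$. An index $i\in\langle n-1\rangle$ is a \emph{peak} if a step $1$ ends
at $i$ and a step $0$ begins there. It is a \emph{valley} if a step $0$ ends at $i$ and a step $1$
begins there. Order the paths pointwise. The least path is $w_{\min}(i)=\max(0,i-n_2)$. It is the
only path without a peak, and its only valley is $n_2$.

Let $(U_j)$ be a point of $\Fl_J(V)$ with values in a field, and put $U_0=0$ and $U_n=V$. Its
\emph{type} is the function $\tau(j)=\rk(U_j\cap V_1)$ on $J\cup\{0,n\}$. There is a largest path
$\bar\tau$ extending $\tau$. Between consecutive elements $j<j'$ of $J\cup\{0,n\}$ it is given by
$$\bar\tau(i)=\min\bigl(\tau(j)+i-j,\ \tau(j')\bigr).$$
For any path $w$ we have:
\begin{itemize}
\item[(a)] $\bar\tau\ge w$ if and only if $\tau\ge w$ on $J$;
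\item[(b)] $\bar\tau=w$ if and only if $\tau=w$ on $J$ and all valleys of $w$ lie in $J$.
\end{itemize}

\medskip\noindent\emph{The filtration.}
Let $I$ be an upward closed set of paths. By (a) and upper semicontinuity of $\rk(U_j\cap V_1)$, the
flags with $\bar\tau\in I$ form a closed subset $Y_J(I)\subset\Fl_J(V)$. We give it the reduced
structure. Forgetting members of a flag can only increase $\bar\tau$, so the $Y_J(I)$ form a cube of
proper $X$-schemes.

List the paths in such a way that every initial segment is upward closed. Then $w_{\min}$ comes
last. Let $I'$ and $I=I'\cup\{w\}$ be consecutive initial segments. The open subscheme
$O_J=Y_J(I)\setminus Y_J(I')$ consists of the flags with $\bar\tau=w$. Consider the cube
$$F_w(J)=\text{fiber of }\ \Gamma_X(Y_J(I))\longrightarrow\Gamma_X(Y_J(I')).$$
By (F4), $F_w(J)\simeq\pi_*o_\sharp\one$, where $o:O_J\to Y_J(I)$ is the inclusion and
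$\pi:Y_J(I)\to X$ is the structure map.

\medskip\noindent\emph{Paths with a peak contribute nothing.}
Suppose that $w$ has a peak at $i$. Let $J\not\ni i$, and consider the proper map
$$g:Y_{J\cup\{i\}}(I)\longrightarrow Y_J(I).$$
Since $g$ carries $Y_{J\cup\{i\}}(I')$ into $Y_J(I')$, we have $g^{-1}(O_J)\subset O_{J\cup\{i\}}$.
The reverse inclusion follows from (b), because $i$ is not a valley of $w$.

We claim that $O_{J\cup\{i\}}\to O_J$ is a pointwise bijection. Take a flag in $O_J$ over a field,
and let $j<i<j'$ be the neighbours of $i$ in $J\cup\{0,n\}$. The path $w$ has no valley strictly
between $j$ and $j'$. So it rises at each step from $j$ to $i$, and is constant from $i$ to $j'$.
A submodule $U_j\subset U_i\subset U_{j'}$ with $\rk(U_i\cap V_1)=w(i)=w(j')$ must therefore contain
$$U_j+(U_{j'}\cap V_1).$$
This submodule has rank $j+w(j')-w(j)=i$, and it meets $V_1$ in $U_{j'}\cap V_1$. It is thus the
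unique choice of $U_i$, which proves the claim.

The edge $F_w(J)\to F_w(J\cup\{i\})$ is $\pi_*$ applied to
$$o_\sharp\one\longrightarrow g_*g^*o_\sharp\one\simeq o_\sharp o^*g_*\one.$$
By the claim and Lemma~\ref{lem:point}, this map is an equivalence. Hence $F_w$ has zero total
fiber. It follows that
$$m(V)\simeq\Sigma^{-1}\tfib_J F_{w_{\min}}(J).$$

\medskip\noindent\emph{The least path.}
Let $w=w_{\min}$. By (b), $O_J$ is empty unless $n_2\in J$. When $n_2\in J$, it is the locus where
$U_{n_2}$ is a complement of $V_1$. These complements form an open subscheme $H$ of $\Gr_{n_2}(V)$,
and taking graphs identifies $H$ with $\Hom(V_2,V_1)$. Write $h:H\to X$ for the projection.

Over $H$ we have $U_{n_2}\cong V_2$ and $V/U_{n_2}\cong V_1$. Put $J'=J\cap\langle n_2-1\rangle$ and
$J''=\{j-n_2:j\in J,\ j>n_2\}$. On the face $n_2\in J$, the restriction of $\Fl_J(V)$ to $H$ is then
$$H\times_X\Fl_{J'}(V_2)\times_X\Fl_{J''}(V_1),$$
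compatibly with the maps of the cube. The cube $F_w$ on this face is obtained from these proper
$H$-schemes by applying $h_!\Gamma_H$. By base change and the projection formula, it is the cube
$$h_!\one\otimes\Gamma_X(\Fl_{J'}(V_2))\otimes\Gamma_X(\Fl_{J''}(V_1)).$$
Here $h_!\one\simeq\Th(\Hom(V_2,V_1))^{-1}$ by (F1) and (F3). The total fiber of the face is
therefore $h_!\one\otimes\Sigma m(V_2)\otimes\Sigma m(V_1)$. The opposite face is zero, so
\eqref{eq:tfib} contributes one desuspension. The definition of $m(V)$ contributes another, and the
lemma follows.
\end{proof}

For a nonsplit algebra, $V$ need not decompose even Zariski locally. To prove invertibility we work
separately over the flag schemes and modulo them. Arguments of this kind are used by Hu~\cite{Hu}
and Bachmann~\cite{Bach} for affine quadrics.

\begin{proof}[Proof of Proposition~\ref{prop:tits}]
For $\A=\OO_X$ and $n\ge2$, Lemma~\ref{lem:levi} gives
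$$m(\OO^n)\simeq S^{-2(n-1),-(n-1)}\otimes\Sigma^{-1}m(\OO^{n-1}).$$
The stated formula follows by induction from $m(\OO)=S^{-1,0}$.

We prove invertibility by induction on the rank $n$, for all $X$ and $\A$ at once. The cases $n\le1$
are clear, so let $n\ge2$ and write $m=m(V)$. By (F5), $m$ is dualizable. Let $c$ be the cofiber of
the evaluation map $\mathrm{ev}:m\otimes m^\vee\to\one$. It is dualizable, its formation commutes
with base change, and it vanishes exactly when $m$ is invertible.

For $0<k<n$, let $R\to\Gr_k(V)$ be the torsor of sections of $V\to V/U$. Over $R$ the module $V$ is
a sum of two modules of smaller rank. By Lemma~\ref{lem:levi} and induction, $c$ pulls back to zero
on $R$. By (F1) it pulls back to zero on $\Gr_k(V)$, and hence on $\Fl_J(V)$ for every nonempty
$J\subset\langle n-1\rangle$. The projection formula now gives
$$c\otimes\Gamma_X(\Fl_J(V))=0\qquad(J\ne\emptyset).$$

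Let $\varepsilon:m\to\Sigma^{-1}\one$ be the projection to the vertex $J=\emptyset$. Its fiber $Q$ is
dualizable, and we have just shown that $Q\otimes c=0$. Since $Q^\vee$ is a retract of
$Q^\vee\otimes Q\otimes Q^\vee$, we also have $Q^\vee\otimes c=0$. So both $\varepsilon$ and
$\varepsilon^\vee$ become equivalences after tensoring with $c$. By the definition of the dual map,
the composite
$$m\otimes(\Sigma^{-1}\one)^\vee\xrightarrow{\ 1\otimes\varepsilon^\vee\ }m\otimes m^\vee
\xrightarrow{\ \mathrm{ev}\ }\one$$
is $\varepsilon\otimes1$ followed by the evaluation of the invertible object $\Sigma^{-1}\one$. Hence
$\mathrm{ev}\otimes c$ is an equivalence, which means that $c\otimes c=0$. Finally, $c$ is a retract
of $c\otimes c^\vee\otimes c$, so $c=0$.
\end{proof}

\end{document}
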